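# Approximating Knapsack in the Time of One Min-Plus Convolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an $\tilde O(m^\rho)$-time algorithm for integer $(\min,+)$-convolution, for any fixed $1<\rho\le 2$, gives an approximation scheme for 0–1 Knapsack running in $\tilde O(n+\varepsilon^{-\rho})$ time. The best previous reduction gave exponent $1+\rho/2$. With the same convolution algorithm, the exponent drops from $1.981$ to $1.9602$. Our reduction is deterministic and handles all capacities at once, and for that task its exponent is optimal. The same method gives a weak approximation scheme running in $\tilde O(n+\varepsilon^{-3/2})$ time, improving the exponent $7/4$.

## 1. Introduction

A Knapsack instance has a capacity $W$ and $n$ items with positive integer profits $p_i$ and weights $w_i$, all at most $U$. For a set $S$ of items, write $p(S)$ and $w(S)$ for its total profit and weight, and let $\mathrm{OPT}=\max\{p(S):w(S)\le W\}$.

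Given $\varepsilon\in(0,1/2]$, an *approximation scheme* finds $S$ with $p(S)\ge(1-\varepsilon)\mathrm{OPT}$ and $w(S)\le W$. A *weak* scheme may use weight $(1+\varepsilon)W$. The notation $\tilde O$ hides factors polynomial in $\log(nU/\varepsilon)$, and hidden constants may depend on $\rho$.

We use the same convolution premise as [6, 16].

> **Conv($\rho$).** The $(\min,+)$-convolution of two arrays of length at most $m$, whose entries are $\beta$-bit integers or $+\infty$, can be computed with failure probability at most $\xi$ in time $m^\rho\,\mathrm{poly}(\beta+\log m+\log(1/\xi))$.

Conv($2$) is trivial. Alman and Vassilevska Williams [1] recently broke the quadratic barrier. Zhou [16, Lemma 3.6], using a 3SUM algorithm of Wang, established Conv($\rho_0$) for $\rho_0=1.9601397040925$.

### Previous results

Deng, Jin and Mao [11] approximated Knapsack in $\tilde O(n+\varepsilon^{-11/5})$ time and Partition in $\tilde O(n+\varepsilon^{-5/4})$ time. Partition has since been solved in deterministic $\tilde O(n+1/\varepsilon)$ time [8], which is essentially optimal under SETH. For Knapsack, the best bounds known to us are as follows.

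| Problem | Time, up to $\tilde O$ | Source |
|---|---|---|
| Approximation | $n+\varepsilon^{-11/5}$ | Deng, Jin, Mao [11] |
| | $n+\varepsilon^{-2}$ | Chen, Lian, Mao, Zhang [5]; Mao [15] |
| | $n+\varepsilon^{-(1+\rho/2)}$, so $n+\varepsilon^{-1.981}$ | Chen, Lian, Mao, Zhang [6], November 2026 |
| | $n+\varepsilon^{-\rho}$, so $n+\varepsilon^{-1.9602}$ | **this paper** |
| Weak approximation | $n+\varepsilon^{-7/4}$ | Chen, Lian, Mao, Zhang [7] |
| | $n+\varepsilon^{-3/2}$ | **this paper** |

### New results

An *$\varepsilon$-frontier* is a list of $\tilde O(1/\varepsilon)$ item sets such that, for every item set $S$, some listed $S'$ satisfies
$$p(S')\ge(1-\varepsilon)p(S)\quad\text{and}\quad w(S')\le w(S).$$
A *weak $\varepsilon$-frontier* only requires $w(S')\le(1+\varepsilon)w(S)$ in the second condition. A frontier solves the corresponding approximation problem for every capacity. Listed sets are given by their profit, their weight and an implicit description. Any one of them can be written out within the time bounds below.

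**Theorem 1.** *Fix $1<\rho\le2$ and assume* Conv($\rho$). *An $\varepsilon$-frontier, and hence a $(1-\varepsilon)$-approximate Knapsack solution, can be computed with high probability in $\tilde O(n+\varepsilon^{-\rho})$ time. The algorithm is deterministic if the convolution algorithm is. In particular, by [16], Knapsack has a randomized approximation scheme running in $\tilde O(n+\varepsilon^{-1.9602})$ time.*

**Theorem 2.** *A weak $\varepsilon$-frontier, and hence a weak approximation for Knapsack, can be computed with high probability in $\tilde O(n+\varepsilon^{-3/2})$ time.*

The bound of Theorem 2 was previously known for *Unbounded* Knapsack [2]. Only the numerical exponent in Theorem 1 depends on the recent convolution algorithms.

A standard construction, in the style of [10, 14], shows that the exponent in Theorem 1 is tight for frontiers.

**Proposition 3.** *If $\varepsilon$-frontiers can be computed in $\tilde O((n+1/\varepsilon)^\rho)$ time, then* Conv($\rho$) *holds.*

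Thus all-capacities Knapsack approximation and $(\min,+)$-convolution have the same optimal exponent. We do not claim this tightness for a single capacity.

### The idea

Suppose profits lie in $[1,2]$, solutions have at most $k$ items, and the allowed error is $\delta$. Put $N=k/\delta$. In a divide-and-conquer algorithm, a level with $m$ subproblems needs accuracy $\delta/m$ in each. This normally produces $m$ arrays of length $N$. We avoid the factor $m$ by an elementary dichotomy.

* Suppose that, for some scale $\eta\in[\delta,1]$, no two small subsets have profit difference in $(\eta,2\eta]$. Then subset profits form separated clusters. The cluster widths of disjoint subproblems **add up** to only about $\eta$. After removing the empty space, the arrays of a whole level have total length $\tilde O(N)$.
* Otherwise there is a difference at every scale. A few such item sets together contain a small *absorber*, which can correct any profit discrepancy of constant size to within $O(\delta)$. This permits a greedy exchange.

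An interval of items, grown until the first method just fails, has both properties: its table is cheap to compute, and it has differences at every scale. We use such intervals as separators in the efficiency order and recurse.

Several ingredients come from earlier work.

* Greedy exchanges appear in [11, 12], and recursion on the inefficient items appears in [15].
* The decomposition into a complemented prefix, a middle and a suffix is from [5].
* Compressing clustered sumsets appears in [11]. A sparse-or-dense dichotomy, based on theorems about long arithmetic progressions, underlies [8].
* The halving in Proposition 7 adapts Chan's construction [4], which builds on Koiliaris and Xu [13].

## 2. Preliminaries

### Cited tools

**Fact A** (Bringmann, Fischer, Nakos [3]). For nonempty $P,Q\subseteq\{0,\dots,L\}$, the sumset $P+Q$ can be computed deterministically in $|P+Q|\,\mathrm{polylog}(L+2)$ time.

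**Fact B** (standard discrepancy bound; see [4, Lemma 2.3]). Let $\mathcal F$ be a family of subsets of $Y$, each of size at most $b$. In deterministic $\tilde O(|Y|+b|\mathcal F|)$ time, one can split $Y$ into two parts so that every $F\in\mathcal F$ has at most $|F|/2+O(\sqrt{b\log(2|\mathcal F|)})$ elements in each part.

**Fact C** (Chi, Duan, Xie, Zhang, in the rectangular form of Bringmann, Dürr, Polak [9]). The $(\min,+)$-convolution of two nondecreasing arrays of length at most $m$, with entries in $\{0,\dots,M\}$, can be computed with high probability in $\tilde O(m\sqrt M)$ time.

We also need *witnesses*, meaning an index pair attaining each finite output entry. Under Conv($\rho$), replace the inputs $f_1[i],f_2[j]$ by $mf_1[i]+i$ and $mf_2[j]$, and read the witness modulo $m$.

For Fact C we use the usual isolation method. Given an index set $I$, convolve the increasing arrays $2(f_1[i]+i)+[i\notin I]$ and $2(f_2[j]+j)$. An output entry is even exactly when it has a witness with $i\in I$. For each entry, a random $I$ of some density $2^{-r}$ contains exactly one witness with constant probability. Further tests, restricting $I$ by one bit of the index, then identify that witness. Trying all densities, repeating, and checking the candidates gives all witnesses in $\tilde O(m\sqrt{M+m})$ time.

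We run every randomized call with a worst-case time bound, and amplify so that with high probability all calls are correct. We assume this event from now on. No other step uses randomness.

### Tables

We prove Theorems 1 and 2 together.

* In *strict mode*, $\tau=0$ and $\rho$ is the exponent in Conv($\rho$).
* In *weak mode*, $\tau=1$ and $\rho=3/2$.

Internally, profits and weights may be negative. They are dyadic rationals of $O(\log(nU/\varepsilon))$ bits, and weights remain integers in strict mode. A "power of two" may have a negative exponent.

A set $A$ *$e$-dominates* a set $S$ if
$$p(A)\ge p(S)-e\quad\text{and}\quad w(A)\le w(S)+\tau e.$$
These errors add along chains of domination and under disjoint unions.

A *table* on an item set $X$ is a list of subsets of $X$, each stored with its exact profit and weight. Unions and complements are represented by pointers. A table *$e$-covers* $S$ if one of its entries $e$-dominates $S$. It is *bounded by $R$* if every entry $A$ has $|p(A)|\le R$ and $\tau|w(A)|\le R$.

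To *thin* a table at unit $u$, keep one lightest entry for each value of $\lfloor p(A)/u\rfloor$. This adds error at most $u$.

A list of items is *normalized* if its profits all lie in $[1,2]$ or all lie in $[-2,-1]$, and, in weak mode, every $|w_i|\le2$. The *mass* of an item is $a_i=|p_i|$, and $a(S)=\sum_{i\in S}a_i=|p(S)|$. Negating all profits and weights of a normalized list $X$ gives a normalized list, denoted $-X$.

## 3. Merging clustered tables

For a finite nonempty $C\subset\mathbb Z$ and a power of two $H\ge1$, let
$$g_C(H)=\max\{c-c':c,c'\in C,\ 0\le c-c'<2H\}.$$
Define the *compressed length* of $C$ by
$$\ell(C)=\min_H\Big(1+\Big\lfloor\frac{\operatorname{diam}C}{H}\Big\rfloor\Big)\big(1+g_C(H)\big).$$
Any $H$ consecutive integers contain at most $1+g_C(H)$ elements of $C$, and we may always take $H>\operatorname{diam}C$. Therefore
$$|C|\le\ell(C)\le1+\operatorname{diam}C.$$

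**Lemma 4 (merging at unit $u$).** *Let $\mathcal A,\mathcal B$ be nonempty tables on disjoint item sets, both bounded by $R$. Let $u$ be a power of two, and put*
$$V=1+R/u,\qquad \pi(A)=\lfloor p(A)/u\rfloor,\qquad C=\pi(\mathcal A)+\pi(\mathcal B),\qquad \ell=\ell(C).$$
*Then $\ell=O(V)$. In time*
$$\tilde O\big(|\mathcal A|+|\mathcal B|+\ell\min\{\ell,V^{\rho-1}\}\big)$$
*we can compute a table of $O(\ell)$ unions $A\cup B$, with $A\in\mathcal A$ and $B\in\mathcal B$, that $2u$-covers every such union.*

*Proof.* We have $\ell\le1+\operatorname{diam}C=O(V)$. Thin both tables at unit $u$, and identify their entries with the elements of $P=\pi(\mathcal A)$ and $Q=\pi(\mathcal B)$. Translate $P$ and $Q$ to have minimum zero, which does not change $\ell$. Compute $C$ by Fact A. Find a minimizing $H$ by one scan of the sorted set $C$ for each power of two. Put $G=1+g_C(H)$ and
$$\phi(x)=2G\lfloor x/H\rfloor+(x\bmod G).$$
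On $P\cup Q$ we have $0\le\phi<2\ell$.

Split each of $P,Q$ into six classes according to the pair $(\lfloor x/H\rfloor\bmod2,\ \lfloor x/G\rfloor\bmod3)$. Fix nonempty classes $P'\subseteq P$ and $Q'\subseteq Q$. We claim that, for $x,x'\in P'$ and $y,y'\in Q'$,
$$\operatorname{sign}\big(\phi(x)+\phi(y)-\phi(x')-\phi(y')\big)=\operatorname{sign}(x+y-x'-y').\tag{1}$$

Let $D=x+y-x'-y'$. Let $E$ be the same signed sum of the quotients $\lfloor\cdot/H\rfloor$, and let $F$ be the same signed sum of the residues modulo $G$. The expression on the left of (1) is $2GE+F$. Moreover, $E$ is even, $|D-HE|\le2H-2$, and $|F|\le2G-2$.

* If $E\ne0$, both $D$ and $2GE+F$ have the sign of $E$.
* If $E=0$, then $|D|<2H$. Since $D$ is a difference of elements of $C$, it follows that $|D|\le G-1$. The choice of classes makes $D-F$ a multiple of $3G$, and $|D-F|<3G$. Hence $D=F$.

This proves (1). In particular, $\phi$ is injective on each class. We treat the at most 36 pairs of classes separately.

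*Strict mode.* Store the weight of entry $x$ at position $\phi(x)$, and put $+\infty$ in unused positions. Convolve the two arrays and output the union given by each witness. By (1), the witness at $\phi(x)+\phi(y)$ has the same rounded profit sum as $(x,y)$. Its weight is no larger. Rounding, including the initial thinning, loses less than $2u$ in profit. The time is $\tilde O(\ell^\rho)$, which is within the bound because $\rho\le2$ and $\ell=O(V)$.

*Weak mode.* For $0\le i\le\max\phi(P')$, let $f_1[i]$ be the minimum of $\lceil w/u\rceil$ over entries $x\in P'$ with $\phi(x)\ge i$, and remember a minimizer. Define $f_2$ from $Q'$ in the same way. Both arrays are nondecreasing, with values in a range of length $O(V)$.

A witness at $\phi(x)+\phi(y)$ gives entries $x',y'$ with $\phi(x')+\phi(y')\ge\phi(x)+\phi(y)$ and no larger rounded weight sum. By (1), $x'+y'\ge x+y$. The error is therefore at most $2u$ in each coordinate. The time is $\tilde O(\ell\sqrt V)$ by Fact C, or $\tilde O(\ell^2)$ by brute force. ∎

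We use two consequences. Apart from reading its input, every merge costs $\tilde O(V^\rho)$. A merge with $\ell=O(1+x)$, for a real $x\ge0$, costs
$$\tilde O(1+xV^{\rho-1}).\tag{2}$$

## 4. Lists with a gap

Let $X$ be normalized and let $s,\eta>0$. We say that $X$ has an *$(s,\eta)$-gap* if there are no $A,B\subseteq X$ with
$$|A|,|B|\le s\quad\text{and}\quad a(A)-a(B)\in(\eta,2\eta].$$
If $s<1$, every list has such a gap.

With $\eta$ fixed, define the *width* of $Y\subseteq X$ at cardinality $c\ge1$ by
$$\gamma(Y,c)=\max\{a(A)-a(B):A,B\subseteq Y,\ |A|,|B|\le c,\ a(A)-a(B)\le2\eta\}.$$

**Lemma 5 (widths add up).** *If $X$ has an $(s,\eta)$-gap and $Y_1,\dots,Y_m\subseteq X$ are disjoint, then*
$$\sum_{j=1}^m\gamma(Y_j,c)\le2\eta\,(1+mc/s).$$

*Proof.* Every width lies in $[0,2\eta]$, which settles the case $c>s$.

Suppose $c\le s$. The gap then forces every width to be at most $\eta$. Take any group of at most $\lfloor s/c\rfloor$ of the sets, and add their widths one at a time. By disjointness, each partial sum is a mass difference of two sets of at most $s$ items. It therefore avoids $(\eta,2\eta]$. The partial sums start at zero and grow by at most $\eta$ per step, so they never exceed $\eta$. At most $1+2mc/s$ such groups cover all the sets. ∎

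**Lemma 6.** *Let $u$ and $\eta$ be powers of two with $u\le\eta/2$. Consider a merge at unit $u$ in which all unions $A\cup B$ are subsets of $Y$ with at most $c$ items, and have profits in an interval of length $d$. Then*
$$\ell=O(1+d/u)\qquad\text{and}\qquad\ell=O\big((1+d/\eta)(1+\gamma(Y,c)/u)\big).$$

*Proof.* We have $0\le p(A\cup B)/u-\pi(A)-\pi(B)<2$. Thus $\operatorname{diam}C\le d/u+2$, which gives the first bound.

For the second, take $H=\eta/(2u)$. If two elements of $C$ differ by less than $2H$, the corresponding unions differ in mass by less than $\eta+2u\le2\eta$. They therefore differ by at most $\gamma(Y,c)$. Hence $g_C(H)\le\gamma(Y,c)/u+2$. ∎

Below, $\Lambda=O(\log(nU/\varepsilon))$ is a power of two that exceeds a sufficiently large absolute constant. It is fixed in Section 6.

**Proposition 7.** *Let $X$ be normalized, and let $k\ge1$ and $\delta\le1$ be powers of two. Put $N=k/\delta$ and assume $|X|,N\le2^\Lambda$. There is an algorithm $\mathrm{Direct}(X,k,\delta)$ with the following properties.*

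1. *It returns a table of $\tilde O(N)$ entries, each with $\tilde O(k)$ items, that $\delta$-covers every subset of $X$ with at most $k$ items.*
2. *If $X$ has an $(s,\eta)$-gap for some $0<s\le k$ and some power of two $\eta\in[\delta,1]$, it runs in $\tilde O(|X|+(k/s)N^\rho)$ time.*

*The algorithm is not given $s$ or $\eta$.*

*Proof.* Put $b=\Lambda^6$, and let $u$ be the largest power of two at most $\delta/(8\Lambda^2k)$.

**Step 1: small tables.** Given a nonempty $Y\subseteq X$, sort it by mass and build a balanced binary tree on the sorted list. The tree has height at most $\Lambda$. For each node $J$ and each $0\le i\le\min(b,|J|)$, we compute a table $\mathcal T(J,i)$ of explicitly stored $i$-element subsets of $J$.

Leaves and the case $i=0$ are trivial. If $J$ has children $J',J''$, merge $\mathcal T(J',i')$ with $\mathcal T(J'',i-i')$ at unit $u$ for every possible $i'$. Concatenate the results and thin at unit $u$. This adds error at most $3u$.

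By induction, a node of height $\lambda$ has error at most $3ui\lambda$ on $i$-element subsets. In particular,
$$\mathcal T(J,i)\ \text{ $3u\Lambda i$-covers every $i$-element subset of $J$.}\tag{3}$$

**Step 2: halving.** Let $\mathcal F$ consist of all entries of all small tables of $Y$. Each thinned table has $O(b/u)$ entries, so $\log|\mathcal F|=O(\Lambda)$. Split $Y$ into two parts using Fact B.

We claim that every $S\subseteq Y$ is $3u\Lambda|S|$-dominated by a set $\hat S\subseteq Y$ with $|\hat S|=|S|$ that has at most
$$\max\{b,\ (1+1/\Lambda)|S|/2\}\tag{4}$$
items in each part.

If $|S|\le b$, take $\hat S=S$. Otherwise, consider the maximal tree nodes $J$ with $|S\cap J|\le b$. They partition $Y$. Each has a parent containing more than $b$ items of $S$, and each level has at most $|S|/b$ such parents. So there are at most $2\Lambda|S|/b$ maximal nodes.

Replace each $S\cap J$ by the entry given by (3). By Fact B, the number of items of the resulting set in either part exceeds $|S|/2$ by at most
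$$\frac{2\Lambda|S|}{b}\cdot O(\sqrt{b\Lambda})=O(|S|\Lambda^{-3/2})\le\frac{|S|}{2\Lambda}.$$
This proves the claim.

Starting from $X$, apply Steps 1 and 2 recursively for $\log_2k\le\Lambda$ rounds. An empty set splits into two empty sets. This gives a *halving tree* with $k$ leaves.

Apply the claim level by level. Every $S\subseteq X$ with $|S|\le k$ is then $3u\Lambda^2k$-dominated by a set of the same size. By (4), that set has at most $\max\{b,(1+1/\Lambda)^\Lambda\}=b$ items in each leaf.

**Step 3: merging upward.** Give each leaf $Y$ of the halving tree the table $\bigcup_i\mathcal T(Y,i)$ from Step 1, or $\{\emptyset\}$ if $Y$ is empty. Merge upward, using unit $uk/m$ to produce the level with $m$ nodes. Return the root table.

The leaf tables contribute total error at most $3u\Lambda k$, and each level of merges contributes $2uk$. The overall error is at most
$$3u\Lambda^2k+3u\Lambda k+2u\Lambda k\le\delta.$$
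Entries on the level with $m$ nodes have at most $bk/m$ items. Consequently every merge, including those in Step 1, has $V=O(b/u)=\tilde O(N)$. This proves part 1.

**Running time.** Assume that $X$ has an $(s,\eta)$-gap. All units are at most $uk\le\eta/2$, so Lemma 6 applies. Each table is read $O(b)$ times, so we charge reading, and the use of Fact B, to the production of the tables.

Consider Step 1 on a set $Y$, and put $\gamma=\gamma(Y,b)$. Fix one level of its sorted tree. Let $d_J$ be the difference between the largest and smallest item mass in node $J$. The mass ranges of these nodes overlap only at endpoints, so $\sum_Jd_J\le1$. In any one merge at $J$, all unions have the same cardinality, so their profits lie in an interval of length $bd_J$. Lemma 6 gives $\ell=O(1+x_J)$, where
$$x_J=\begin{cases}(bd_J/\eta)(1+\gamma/u)&\text{if }d_J>\eta,\\ bd_J/u&\text{if }d_J\le\eta.\end{cases}$$

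To bound the second kind, cover $[1,2]$ by $1/\eta$ intervals of length $\eta$. Take the nodes with $d_J\le\eta$ whose smallest mass lies in one such interval. All their items differ in mass by at most $2\eta$, and hence by at most $\gamma$. Their values $d_J$ therefore sum to at most $\gamma$. Thus $\sum_{J:\,d_J\le\eta}d_J\le\gamma/\eta$, and
$$\sum_Jx_J\le(2b/\eta)(1+\gamma/u).$$
There are $O(b^2)$ merges per node. By (2), Steps 1 and 2 on $Y$ take
$$\tilde O\big(|Y|+\eta^{-1}(1+\gamma(Y,b)/u)\,N^{\rho-1}\big)$$
time. One level of the halving tree consists of at most $k$ disjoint sets $Y$. By Lemma 5,
$$\sum_Y\frac{1+\gamma(Y,b)/u}{\eta}\le\frac k\eta+\frac{2(1+bk/s)}u=\tilde O(Nk/s).$$
So Steps 1 and 2 meet the time bound.

Finally, consider the level of Step 3 with $m$ nodes, and put $c=bk/m$. By Lemmas 6 and 5, its compressed lengths sum to
$$O\Big(\frac c\eta\Big(m+\frac m{uk}\sum_Y\gamma(Y,c)\Big)\Big)=O\Big(\frac{bk}\eta+\frac bu\Big(1+\frac{bk}s\Big)\Big)=\tilde O(Nk/s).$$
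Each merge costs $\tilde O(\ell N^{\rho-1})$, which proves part 2. ∎

## 5. Lists without a gap

Let $\delta\le1$ be a power of two. Call a set of items *$(s,\delta)$-flexible* if it has no $(s,\eta)$-gap for any power of two $\eta\in[\delta,1]$.

Call $Z$ a *$\delta$-absorber* if there is $z\ge0$ such that, for every $x\in[z,z+2]$, some $Z^-,Z^+\subseteq Z$ satisfy
$$x-2\delta\le a(Z^-)\le x\le a(Z^+)\le x+2\delta.$$
In particular, $z+2\le a(Z)$.

**Lemma 8.** *Put $h=1+\log_2(1/\delta)$. The union of $2h$ disjoint $(s,\delta)$-flexible subsets of a normalized list contains a $\delta$-absorber of mass at most $8hs$.*

*Proof.* Assign each scale $\eta\in\{\delta,2\delta,\dots,1\}$ to two of the sets, and number the sets in nondecreasing order of scale. In set $r$, with scale $\eta$, choose $A_r,B_r$ of size at most $s$ such that
$$d_r=a(A_r)-a(B_r)\in(\eta,2\eta].$$
The scales below $\eta$ sum to $\eta-\delta$, so
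$$\sum_{r'<r}d_{r'}\ge2\eta-2\delta\ge d_r-2\delta.$$
By induction on $r$, consecutive subset sums of $d_1,\dots,d_r$ differ by at most $2\delta$. Also $\sum_rd_r>2$, because two sets have scale $1$.

Put $Z=\bigcup_r(A_r\cup B_r)$ and $z=\sum_ra(B_r)$. By choosing $A_r$ or $B_r$ for each $r$, we obtain a subset of $Z$ whose mass is $z$ plus any prescribed subset sum of the $d_r$. So $Z$ is an absorber. It has at most $4hs$ items, each of mass at most $2$. ∎

The next lemma makes no assumption about which items of the absorber a solution already uses. We choose them afresh, and the weight saved by the exchange pays for this.

**Lemma 9 (exchange).** *Let $X$ be normalized and sorted by nondecreasing $w_i/a_i$. Let $Z\subseteq X$ be a $\delta$-absorber with $a(Z)\le\zeta$, and let $S\subseteq X$. Suppose that all items of $E\subseteq X\setminus S$ precede $Z$, and all items of $F\subseteq S$ follow $Z$. Put $m=\min\{a(E),a(F)\}$.*

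*Then there are $E'\subseteq E$, $F'\subseteq F$ and $Z'\subseteq Z$ such that $S'=(S\setminus(F'\cup Z))\cup E'\cup Z'$ satisfies*
$$a(E'),a(F')\in[m-3\zeta,m],\qquad|a(S')-a(S)|\le2\delta,\qquad w(S')\le w(S).$$

*Proof.* If $m\le3\zeta$, take $E'=F'=\emptyset$ and $S'=S$.

Otherwise, let $z$ be as in the definition of an absorber, so that $2\le z+2\le\zeta$. Since masses are at most $2$, we can choose $E'$ with $a(E')\in[m-\zeta-2,m-\zeta]$. Put $y=a(E')+z-a(S\cap Z)$. Then
$$y\ge m-3\zeta>0\quad\text{and}\quad y+2\le m.$$
So we can choose $F'$ with $a(F')\in[y,y+2]$. It follows that
$$x:=a(F')-a(E')+a(S\cap Z)\in[z,z+2].$$
For any choice of $Z'$, we have $a(S')-a(S)=a(Z')-x$.

Let $\mu-\sigma$ and $\mu+\sigma$ be the smallest and largest ratios $w_i/a_i$ in $Z$. Take $Z'=Z^-$ if $\mu\ge0$, and $Z'=Z^+$ otherwise. Then $|a(Z')-x|\le2\delta$ and $\mu(a(Z')-x)\le0$.

The quantity $w_i-\mu a_i$ is at most $-\sigma a_i$ on $E$, at least $\sigma a_i$ on $F$, and at most $\sigma a_i$ in absolute value on $Z$. Hence
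$$w(S')-w(S)\le\mu\big(a(Z')-x\big)+\sigma\big(a(Z)-a(E')-a(F')\big).$$
The right side is nonpositive, since $a(E')\ge m-2\zeta>\zeta\ge a(Z)$. ∎

## 6. The recursion

**Proposition 10.** *Let $X$ be normalized, let $k\ge1$ and $\delta\le1$ be powers of two, and put $N=k/\delta$. There is an algorithm $\mathrm{Solve}(X,k,\delta)$, running in $\tilde O(|X|+N^\rho)$ time, that returns a table $\delta$-covering every subset of $X$ with at most $k$ items. The table has $\tilde O(N)$ entries, each with $\tilde O(k)$ items.*

This section proves the proposition. Since $\rho>1$, we can fix a constant power of two $K>8$ with
$$7K(8/K)^\rho\le1/2.\tag{5}$$
For the initial call, choose $\Lambda=\Theta(\log(|X|+N+2))$ large enough that $|X|\le2^\Lambda$ and $256K\Lambda N\le2^\Lambda$. Neither $|X|$ nor $N$ increases in a recursive call, so we keep this $\Lambda$ throughout.

If $k<K$, return $\mathrm{Direct}(X,k,\delta)$. Every list has a $(1/2,1)$-gap, so this takes $\tilde O(|X|+N^\rho)$ time.

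Otherwise, sort $X$ by nondecreasing $w_i/a_i$ and put
$$q=\frac kK,\qquad t=2K,\qquad s=\frac q{48\Lambda},\qquad\zeta=\frac q6,\qquad\delta_0=\frac\delta{64K\Lambda}.$$

### 6.1 Separators

To *try* a sublist $I$, run $\mathrm{Direct}(I,4k,\delta_0)$ and abort if it exceeds the time bound of Proposition 7(2) for this $s$. Since $4k/s=O(\Lambda)$, a try costs $\tilde O(|X|+N^\rho)$. A successful try returns a correct table. An aborted try proves that $I$ is $(s,\delta_0)$-flexible.

We cut a *segment* from the front of a nonempty list as follows.

1. Try the whole list. If this succeeds, the whole list is the segment.
2. Otherwise, binary search for a successful prefix $I$ whose extension by the next item $i$ is aborted. The search maintains a successful prefix, initially empty, and a longer aborted prefix, so it needs no monotonicity. The segment is $I\cup\{i\}$. Keep the table for $I$ and the table $\{\emptyset,\{i\}\}$.

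Every segment thus comes with at most two tables. It is flexible unless it exhausts the list.

Scanning from left to right, partition $X$ into consecutive parts
$$Y_1,\ M_1,\ Y_2,\ M_2,\ \dots,\ Y_t,\ M_t,\ Y_{t+1}.$$
For $j\le t$, the block $Y_j$ consists of the next $q$ items, and the separator $M_j$ consists of the next $2\Lambda$ segments. The last block $Y_{t+1}$ is the remainder. If the items run out, the current part is shorter and all later parts are empty.

We have $1+\log_2(1/\delta_0)\le\Lambda$ and $8\Lambda s=\zeta$. Lemma 8 therefore gives:

> $(\ast)$ If any item follows $M_j$, then $M_j$ contains a $\delta_0$-absorber of mass at most $\zeta$.

Write $Y=Y_1\cup\dots\cup Y_{t+1}$. Write $Y_{<j}$, $Y_{>j}$ and so on for the corresponding unions of these $t+1$ blocks.

**Lemma 11.** *Every $S\subseteq X$ with $|S|\le k$ is $4\delta_0$-dominated by a set $S^*\subseteq X$ such that $|S^*|\le4k$ and, for some $1\le j\le t$,*
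$$|Y_{<j}\setminus S^*|\le q\quad\text{and}\quad|S^*\cap Y_{>j}|\le q.$$

*Proof.* Either $Y_{t+1}$ is empty, or $|Y_{\le t}|=2k\ge a(S)$. In both cases $a(S\cap Y)\le a(Y_{\le t})$. So we can choose $j\le t$ with
$$a(Y_{<j})\le a(S\cap Y)\le a(Y_{\le j}).$$

First take $E=Y_{<j}\setminus S$ and $F=S\cap Y_{\ge j}$. Then
$$a(F)-a(E)=a(S\cap Y)-a(Y_{<j})\ge0.$$
If $E$ is empty, do nothing. Otherwise $j>1$ and $F$ is nonempty, so by $(\ast)$ we can apply Lemma 9 with an absorber in $M_{j-1}$. In either case, the resulting set $S_1$ satisfies
$$a(Y_{<j}\setminus S_1)\le3\zeta\quad\text{and}\quad a(S_1\cap Y)\le a(Y_{\le j})+3\zeta.$$

Next take $E=Y_{\le j}\setminus S_1$ and $F=S_1\cap Y_{>j}$. Now $a(F)-a(E)\le3\zeta$. If $F$ is empty, do nothing. Otherwise, apply Lemma 9 with an absorber in $M_j$. Here $m\ge a(F)-3\zeta$, so the resulting set $S^*$ satisfies $a(S^*\cap Y_{>j})\le6\zeta=q$. This second exchange removes nothing from $Y_{<j}$.

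Masses are at least $1$, so both cardinality bounds follow. The two exchanges do not increase the weight, and they change the mass by at most $4\delta_0$ in total. Finally, $|S^*|\le a(S^*)\le2k+4\delta_0\le4k$. ∎

### 6.2 Recursive calls

Starting from $\{\emptyset\}$, merge the tables of all segments at unit $\delta_0$. Call the result $\mathcal M$. There are at most $4K\Lambda$ segments and at most $8K\Lambda$ merges. Hence $\mathcal M$ covers every subset of $\bigcup_jM_j$ with at most $4k$ items, with error at most $20K\Lambda\delta_0$.

Make the following recursive calls, all with parameters $(q,\delta/8)$.

* Compute a table $\mathcal R$ for $Y_{t+1}$, once.
* For each $j\le t$, compute a table $\mathcal A_j$ for $Y_j$.
* For each $j\le t$, compute a table $\mathcal B_j$ for $Y_{j+1}\cup\dots\cup Y_t$.
* For each $j\le t$, compute a table for $-Y_{<j}$. Replace each entry by its complement in $Y_{<j}$, with the original signs, and call the result $\mathcal C_j$.

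If $D'$ $e$-dominates $D$ in the negated list, then $Y_{<j}\setminus D'$ $e$-dominates $Y_{<j}\setminus D$ in the original list. So $\mathcal C_j$ covers, with error $\delta/8$, every subset of $Y_{<j}$ that omits at most $q$ items.

For each $j$, the tables $\mathcal M,\mathcal C_j,\mathcal A_j,\mathcal B_j,\mathcal R$ lie on disjoint item sets. Merge them at unit $\delta_0$. Concatenate the results over all $j$, thin at unit $\delta_0$, and return this table.

### 6.3 Analysis

**Error.** Given $S$ with $|S|\le k$, take $S^*$ and $j$ from Lemma 11. Each of the five tables covers its part of $S^*$. The errors from Lemma 11, the table $\mathcal M$, the four recursive tables, the four merges and the thinning total at most
$$4\delta_0+20K\Lambda\delta_0+4\cdot\frac\delta8+8\delta_0+\delta_0\le\delta.$$

**Size.** An output entry consists of an entry of $\mathcal M$, at most $2k$ items of $Y_{\le t}$, and an entry of $\mathcal R$. The maximum cardinality $c(k)$ therefore satisfies $c(k)\le\tilde O(k)+c(k/K)$. This gives $c(k)=\tilde O(k)$. Hence all merges in Section 6.2 have $V=\tilde O(N)$, and the output has $\tilde O(N)$ entries.

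**Time.** A call makes polylogarithmically many tries and merges. Its own work is $\tilde O(|X|+N^\rho)$, with the same hidden factor throughout the recursion. It makes $6K+1\le7K$ recursive calls, each with $N$ replaced by $8N/K$. By (5), the terms $N^\rho$ at depth $i$ sum to at most $2^{-i}N^\rho$, where $N$ now refers to the initial call.

It remains to bound the list lengths. The remainder $Y_{t+1}$ is passed to only one child. Each of the other $6K$ children receives at most $2k$ items, and $k\le(k/\delta)^\rho$ in every call. If $n_i$ is the total list length at depth $i$, then
$$n_{i+1}\le n_i+12K\cdot2^{-i}N^\rho.$$
So $n_i=O(|X|+N^\rho)$ at each of the $O(\log(2k))$ depths. This proves Proposition 10. ∎

To write out an entry, follow its pointers. The two sides of a union come from separate subcomputations, and a complement costs one scan of a child's list. The expansion therefore stays within the time bound of the algorithm.

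## 7. Proofs of the main results

### Proof of Theorems 1 and 2

Fix a power of two $P\in[1,2nU]$ and divide all profits by $P$. In weak mode, also fix a power of two $Q\in[1,2nU]$ and divide all weights by $Q$. Call a set $S$ *relevant* if now $p(S)\le1$ and $\tau w(S)\le1$. Discard every item that is not relevant on its own. We will build a table that $(\varepsilon/2)$-covers all relevant sets.

Put $\kappa=(1+\lceil\log_2U\rceil)^2$. Let $\theta$ be the largest power of two at most $\varepsilon/(6\kappa+6)$.

*Small items.* Sort the items with $p_i\le\theta$ by nondecreasing $w_i/p_i$, and form the table of all relevant prefixes. Let $S$ be a relevant set of small items. The longest prefix with profit at most $p(S)$ has profit at least $p(S)-\theta$. Its weight is at most $w(S)$, by optimality of the fractional greedy solution. So this table $\theta$-covers $S$.

*Other items.* Group these by the power of two $\alpha$ with $p_i\in[\alpha,2\alpha)$. In weak mode, also group them by the power of two $\beta$ with $w_i\in[\beta,2\beta)$. In strict mode, put $\beta=1$. There are at most $\kappa$ groups.

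A relevant set contains at most
$$k=1/\max\{\alpha,\tau\beta\}$$
items of a group, and $1\le k\le1/\theta$. Divide the group's profits by $\alpha$ and its weights by $\beta$. This makes it normalized. Apply Proposition 10 with this $k$ and with $\delta=\theta k\le1$, so that $N=1/\theta$.

Undo this last scaling. Since $\alpha k\le1$ and $\tau\beta k\le1$, the table has error at most $\theta$ and is bounded by $\tilde O(1)$.

*Combining.* Starting from $\{\emptyset\}$, merge the at most $\kappa+1$ tables at unit $\theta$. The total error is at most $3(\kappa+1)\theta\le\varepsilon/2$. The table has $\tilde O(1/\varepsilon)$ entries, and the time is $\tilde O(n+\varepsilon^{-\rho})$.

Repeat this for all polylogarithmically many choices of $P$, and of $Q$ in weak mode, and concatenate the tables together with the empty set. For a nonempty $S$, consider the choice with $P/2<p(S)\le P$ and, in weak mode, $Q/2<w(S)\le Q$, in the original units. Some entry $S'$ then satisfies
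$$p(S')\ge(1-\varepsilon)p(S)\quad\text{and}\quad w(S')\le(1+\tau\varepsilon)w(S).$$
This is the required frontier. For a capacity $W$, return its most profitable entry of weight at most $(1+\tau\varepsilon)W$. Strict mode gives Theorem 1, and weak mode gives Theorem 2. ∎

### Proof of Proposition 3

Let $f_1,f_2$ be indexed by $0,\dots,m-1$, and shift their finite entries into $[0,L]$. Put $M=2m$ and $Q=2L+1$. Create the following items.

* For each finite $f_1[i]$, an item of profit $4M+i$ and weight $Q(4M+i)+f_1[i]$.
* For each finite $f_2[j]$, an item of profit $5M+j$ and weight $Q(5M+j)+f_2[j]$.

For $0\le z\le2m-2$, a set has profit $9M+z$ exactly when it consists of one item of each kind with $i+j=z$. Its weight is then
$$Q(9M+z)+f_1[i]+f_2[j]<Q(9M+z+1).$$
Every set of larger profit is therefore heavier.

Compute an $\varepsilon$-frontier with $\varepsilon=1/(10M)$. Profits are integers, so the frontier loses no profit on sets of profit below $10M$. Hence it contains a lightest set of profit exactly $9M+z$ whenever one exists. The weight of that set gives the convolution entry at $z$. If there is no such set, the entry is $+\infty$. Repetition reduces the failure probability as required. ∎

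## References

1. J. Alman and V. Vassilevska Williams. *Truly Subquadratic 3SUM and Truly Subcubic APSP via Triangles in Sparse Lopsided Graphs.* arXiv:2610.06783.
2. K. Bringmann and A. Cassis. *Faster Knapsack Algorithms via Bounded Monotone Min-Plus-Convolution.* ICALP 2022. arXiv:2205.08493.
3. K. Bringmann, N. Fischer and V. Nakos. *Deterministic and Las Vegas Algorithms for Sparse Nonnegative Convolution.* SODA 2022.
4. T. M. Chan. *Derandomizing Pseudopolynomial Algorithms for Subset Sum.* arXiv:2601.01390.
5. L. Chen, J. Lian, Y. Mao and G. Zhang. *A Nearly Quadratic-Time FPTAS for Knapsack.* STOC 2024. arXiv:2308.07821.
6. L. Chen, J. Lian, Y. Mao and G. Zhang. *A Note on Truly Subquadratic Time FPTAS for Knapsack.* arXiv:2611.22809.
7. L. Chen, J. Lian, Y. Mao and G. Zhang. *Weakly Approximating Knapsack in Subquadratic Time.* arXiv:2504.15001.
8. L. Chen, J. Lian, Y. Mao and G. Zhang. *Approximating Partition in Near-Linear Time*, STOC 2024, arXiv:2402.11426; and *A Note on Deterministic FPTAS for Partition*, arXiv:2501.12848.
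9. K. Bringmann, A. Dürr and A. Polak. *Even Faster Knapsack via Rectangular Monotone Min-Plus Convolution and Balancing.* arXiv:2404.05681, Appendix B. This adapts S. Chi, R. Duan, T. Xie and T. Zhang, *Faster Min-Plus Product for Monotone Instances*, STOC 2022.
10. M. Cygan, M. Mucha, K. Węgrzycki and M. Włodarczyk. *On Problems Equivalent to (min,+)-Convolution.* ACM Transactions on Algorithms, 2019.
11. M. Deng, C. Jin and X. Mao. *Approximating Knapsack and Partition via Dense Subset Sums.* SODA 2023.
12. C. Jin. *An Improved FPTAS for 0-1 Knapsack.* ICALP 2019. arXiv:1904.09562.
13. K. Koiliaris and C. Xu. *Faster Pseudopolynomial Time Algorithms for Subset Sum.* ACM Transactions on Algorithms, 2019.
14. M. Künnemann, R. Paturi and S. Schneider. *On the Fine-Grained Complexity of One-Dimensional Dynamic Programming.* ICALP 2017.
15. X. Mao. *$(1-\varepsilon)$-Approximation of Knapsack in Nearly Quadratic Time.* STOC 2024. arXiv:2308.07004.
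16. H. Zhou. *Bounded Knapsack in Truly Subquadratic Time.* arXiv:2611.15792.
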